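\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{Front evolution of the one-dimensional Kesten--Sidoravicius infection model with unequal jump rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kesten--Sidoravicius model describes an infection carried by a Poisson cloud of random walks: a susceptible particle becomes infected when it meets an infected one. If the two types jump at different rates, the dynamics is not monotone and the subadditive proof of the shape theorem does not apply. We study this case in dimension one and follow the front, that is, the position of the rightmost infected particle. For all positive jump rates and every density, we prove a law of large numbers with positive speed, a shape theorem, an invariance principle with positive variance, and the convergence of the law of the configuration seen from the front. The results also hold for finite-range walks and on cylinders of any width.
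\end{abstract}

\section{Introduction}

Place independent Poisson numbers of susceptible particles, with mean $\rho$, on the sites of $\Z^d$, and add finitely many infected particles. Susceptible and infected particles perform independent simple random walks with jump rates $D_S$ and $D_I$. A susceptible particle becomes infected, for ever, as soon as it shares a site with an infected one. This is a basic model for an epidemic in a moving population and for the autocatalytic reaction $X+Y\to2X$. The central question is whether the infection spreads at a deterministic asymptotic speed; see \cite{KRS} for a survey.

Kesten and Sidoravicius proved that the growth is at most linear for all rates and at least linear when $D_S=D_I$ \cite{KS05}. In the latter case they also proved a shape theorem \cite{KS08}. A shape theorem is known as well for the frog model, $D_S=0$ \cite{AMPR,RS}. Both cases are monotone: infecting more particles can only help the infection. When $0<D_S\ne D_I$, an earlier infection changes the trajectory of a particle, which may then miss particles that it would otherwise have met. The monotone coupling is lost, and subadditivity with it. Dauvergne and Sly \cite{DS} established linear growth for unequal rates, but their result does not give the existence of a speed.

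In dimension one the fluctuations have also been studied. Central limit theorems for the front were proved by Comets, Quastel and Ram\'irez \cite{CQR} for the frog model and by B\'erard and Ram\'irez \cite{BR} for $D_S=D_I$. The second paper also treats $D_I>D_S$, but for a modified dynamics in which every site once visited by the infection stays infectious. For the original model with $0<D_S\neq D_I$, to our knowledge, even the law of large numbers on $\Z$ was open.

We settle the one-dimensional problem for all $D_S,D_I,\rho>0$. The law of the configuration seen from the front converges (Theorem~\ref{thm:ergodic}), the front satisfies a strong law of large numbers and a non-degenerate invariance principle (Theorem~\ref{thm:limit}), and the shape theorem holds (Corollary~\ref{cor:shape}). We never use the ordering of nearest-neighbour trajectories. The two types may therefore have unrelated finite-range jump kernels, and $\Z$ may be replaced by a cylinder $\Z\times(\Z/N\Z)^{d-1}$. Our constants depend on $N$, and we do not obtain the shape theorem on $\Z^d$ for $d\geq2$.

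We follow the scheme devised by Blondel, Deshayes and Toninelli \cite{BDT} for another non-monotone system, the Fredrickson--Andersen one spin facilitated model. It builds on work on the East model \cite{Blo,GLM}; see \cite{HT} for later developments. They bound the dynamics from below by a simpler process, a contact process, which they restart after each failure. This gives ballistic motion and enough control to prove relaxation far from the front. Two copies are then matched near their fronts by repeating an unlikely event until it occurs, and the limit theorems follow from the resulting mixing.

Here the simpler process is the maximum of the free walks started by recently infected particles. If the susceptible cloud has been depleted over a distance $L$ ahead of the front, this maximum advances by much more than $L$ in a time of order $L^2$. The depleted zone then shrinks, and we restart the comparison at the new scale. This yields ballistic motion at every density, uniformly in the number and positions of the particles already infected (Section~\ref{sec:ballistic}). In Section~\ref{sec:far} we deduce that the cloud is close to equilibrium far ahead of the front and that no susceptible particle survives far behind it. The coupling is built in Section~\ref{sec:coupling}, and the limit theorems are proved in Section~\ref{sec:limit}.

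Two further ideas are borrowed. The description of the susceptible particles as a conditionally Poisson cloud, and the analysis of the recovery of a front after a slowdown, go back to Sly's work on multi-particle diffusion limited aggregation \cite{Sly}; Poisson decompositions are also central in \cite{DS}. The use of exponential weights and of a space-time line separating old particles from new ones comes from \cite{CQR,BR}.

\section{Model and main results}

\subsection{The infection process}

Let $H$ be a finite abelian group and $G=\Z\times H$. We write $h(x)$ for the first coordinate of $x\in G$ and call it the \emph{height} of $x$. Let $p_S,p_I:G\to[0,\infty)$ be symmetric functions, each with a finite support that generates $G$. Let $R$ be the maximum of $|h|$ on these supports. An \emph{$S$-walk} is a continuous-time random walk that jumps by $z$ at rate $p_S(z)$, and an \emph{$I$-walk} is defined in the same way. The model of the introduction on $\Z$ corresponds to $H=\{0\}$, $p_S(\pm1)=D_S/2$ and $p_I(\pm1)=D_I/2$.

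Each particle $i$ carries an $S$-walk $S^i$ started at its initial position and an $I$-walk $Y^i$ started at $0$. All these walks are independent. The particle follows $S^i$ until the first time $t_i$ at which it shares a site with an infected particle. From then on it is infected and follows $S^i_{t_i}+Y^i_t-Y^i_{t_i}$. For initially infected particles, $t_i=0$.

Fix $\rho>0$. A \emph{standard initial condition} consists of a finite non-empty set of infected particles and of independent Poisson$(\rho)$ numbers of susceptible particles on the other sites. The \emph{configuration} $\eta_t$ records the number of particles of each type at each site. The \emph{front} $X_t$ is the largest height of an infected particle at time $t$.

Constants may depend on $H,p_S,p_I$ and $\rho$, and the values of $c$, $C$, $C_k$ may change from line to line. We write $f(t)=O(t^{-\infty})$ if $|f(t)|\le C_kt^{-k}$ for all $k\geq 1$ and $t\ge1$.

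\subsection{Main results}

Let $\tilde\mu_t$ be the law of $\eta_t(\,\cdot+(X_t,0))$, the configuration seen from the front. We denote by $\|\pi-\pi'\|_\Lambda$ the total variation distance between the restrictions of two laws to $\Lambda\subset G$.

\begin{theorem}\label{thm:ergodic}
There exist $\alpha>0$ and a probability measure $\nu$ on configurations such that, for every standard initial condition,
\[
\|\tilde\mu_t-\nu\|_{\{h\ge-\alpha t\}}=O(t^{-\infty}).
\]
\end{theorem}

\begin{theorem}\label{thm:limit}
There exist $v,\varsigma\in(0,\infty)$ such that, for every standard initial condition,
\[
\frac{X_t}{t}\xrightarrow[t\to\infty]{}v\qquad\text{almost surely},
\]
and the process $\big((X_{Nt}-vNt)/(\varsigma\sqrt N)\big)_{t\in[0,1]}$ converges in law to standard Brownian motion as $N\to\infty$.
\end{theorem}

\begin{corollary}\label{cor:shape}
Start from a standard initial condition, and let $\mathcal I_t$ be the set of sites visited by infected particles up to time $t$. For every $\epsilon>0$, almost surely for all large $t$,
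\[
\{|h|\le(v-\epsilon)t\}\subset\mathcal I_t\subset\{|h|\le(v+\epsilon)t\},
\]
and the set on the left contains no susceptible particle at time $t$.
\end{corollary}

\subsection{An auxiliary process: visible and hidden particles}

We shall restart the process at random times, so we need more general initial conditions.

\begin{definition}
A \emph{state} is a triple $\sigma=(I,J,u)$. Here $I\ne\emptyset$ and $J$ are finite multisets of sites with disjoint supports, and $u:G\to[0,\rho]$ vanishes on $I$. Under $\P_\sigma$ we start with infected particles at $I$, susceptible particles at $J$, and a Poisson cloud of further susceptible particles with intensity $u$.
\end{definition}

A particle of the cloud is \emph{hidden} until it is infected. All other particles are \emph{visible}. Let $\F_t$ be generated by the walks, up to time $t$, of the particles that are visible at time $t$. Let $I_t$ and $J_t$ be the positions of the infected particles and of the visible susceptible particles. Set
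\begin{equation}\label{eq:u}
u_t(x)=\mathrm E_x\big[u(S_t);\ S_{t-s}\notin I_s\text{ for all }s\in[0,t]\big],
\end{equation}
where $\mathrm E_x$ acts only on an auxiliary $S$-walk started at $x$.

\begin{lemma}\label{lem:poisson}
Given $\F_T$, where $T$ is a finite stopping time, the hidden particles form a Poisson cloud with intensity $u_T$. The process $\sigma_t=(I_t,J_t,u_t)$ is strong Markov and evolves as follows.
\begin{enumerate}
\item Outside $I_t$ we have $\partial_tu_t(x)=\sum_zp_S(z)(u_t(x+z)-u_t(x))$.
\item At each site $x$ of $I_t$, an infected particle appears at rate $\sum_zp_S(z)u_t(x+z)$.
\item Visible particles jump and infect each other according to the rules of the model. When an infected particle lands on $x$, a Poisson number of infected particles, with mean $u_{t-}(x)$, appears there, and $u_t(x)$ is set to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the walks of the visible particles. Until a hidden particle is infected, the infected particles trace a fixed subset of space-time. The sets $\Gamma_t$ of $S$-trajectories that hit this subset by time $t$ increase with $t$ and have finite intensity. Let $t'$ be the first time at which $\Gamma_t$ contains a trajectory of the cloud. A Poisson process is independent on disjoint sets, so the trajectories outside $\Gamma_{t\wedge t'}$ still form a Poisson process, with the restricted intensity. Now repeat from time $t'$.

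Since $p_S$ is symmetric, reversing time gives \eqref{eq:u}. The rates are the increments of the intensity of $\Gamma_t$. There is no explosion: as $u_t\le\rho$, the number of visible particles is dominated by a branching process with bounded rates and finite mean offspring. Stopping times are handled by approximation from above.
\end{proof}

The same proof applies if we also uncover each hidden particle at the first time that the past of its two walks satisfies a prescribed condition. The remaining ones are then Poisson with a smaller intensity. We use this in Section~\ref{sec:coupling}.

\subsection{Comparison with free walks}

\begin{lemma}\label{lem:fresh}
Let $Q\subset G\times(0,\infty)$ and let $\mathcal A$ be a set of trajectories, both deterministic. Suppose that, for every $(x,s)\in Q$, an $I$-walk started at $x$ at time $s$ belongs to $\mathcal A$ with probability at least $p$. Then the probability that at least $N$ particles are infected at points of $Q$, and that none of their subsequent trajectories belongs to $\mathcal A$, is at most $(1-p)^N$.
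\end{lemma}

\begin{proof}
Condition on all the walks $S^i$, and reveal the entire walks $Y^i$ one at a time in the order of infection. The identity, place and time of the next infection are determined by what has been revealed, and the next walk is independent of it.
\end{proof}

The \emph{leader} is the earliest infected among the infected particles at height $X_t$, with ties broken by a fixed rule. Let $Z_t$ be the sum of the height increments of the jumps made by leaders up to time $t$. It has the law of the height of an $I$-walk, with respect to $(\F_t)$. A jump of the leader by $z$ changes the front by at least $h(z)$, and no other transition lowers the front. Therefore
\begin{equation}\label{eq:ZA}
X_t=X_0+Z_t+A_t,\qquad\text{with $A$ non-decreasing and }A_0=0.
\end{equation}
The random walk estimates that we need are collected in Appendix~\ref{app}.

\section{Ballistic motion of the front}\label{sec:ballistic}

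\subsection{One step of acceleration}

For large $L$ we set $\kappa=\kappa(L)=(\log L)^{1/3}$.

\begin{lemma}\label{lem:step}
Let $L$ be large, and let $\sigma$ be any state with $u\ge\rho/4$ at all heights at least $X_0+2L$. With probability at least $1-e^{-c\sqrt{\log L}}$, we have
\[
X_{2L^2}\ge X_0+5\kappa L
\]
and an infection occurs during $(0,L^2]$ at a height within $\kappa L$ of $X_0$.
\end{lemma}

\begin{proof}
Assume $X_0=0$. Let $w$ be the trajectory of an infected particle that starts at height $0$. It is an $I$-walk independent of the cloud. By \eqref{eq:max}, outside an event of probability $2e^{-c\sqrt{\log L}}$ we have $|h(w)|\le L(\log L)^{1/4}$ on $[0,L^2]$. Fix such a $w$.

By Lemma~\ref{lem:meet}, an $S$-walk started at a height in $[2L,3L]$ meets $w$ by time $L^2$ with probability at least $e^{-C\sqrt{\log L}}$. Its height leaves $[-\kappa L,\kappa L]$ by that time with probability at most $2e^{-c\kappa^2}$, which is much smaller. The number of $S$-trajectories of the cloud that do the former and not the latter is thus Poisson with mean at least $cLe^{-C\sqrt{\log L}}$. It exceeds $\sqrt L$ except with probability $e^{-c\sqrt L}$.

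Each of these particles follows its $S$-trajectory until it is infected, and this happens at the latest when the trajectory meets $w$. So, whatever the other particles do, it is infected by time $L^2$ at a height in $[-\kappa L,\kappa L]$.

By \eqref{eq:lclt}, an $I$-walk started from such a space-time point is at height at least $5\kappa L$ at time $2L^2$ with probability at least $e^{-C\kappa^2}\ge L^{-1/4}$. Lemma~\ref{lem:fresh} bounds the remaining probability of failure by $(1-L^{-1/4})^{\sqrt L}$.
\end{proof}

\subsection{Restart argument}

In the rest of this section the initial state satisfies, for some $L_0\ge1$,
\begin{equation}\label{eq:init}
u(x)\ge\rho/2\qquad\text{whenever }h(x)\ge X_0+L_0.
\end{equation}
Unless stated otherwise, constants depend neither on the state nor on $L_0$.

Let $g(s)=\sqrt s\,(\log(e+s))^{1/8}$. This function is increasing, and it is subadditive because $g(s)/s$ decreases. We measure the length of the depleted zone by
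\[
\ell_t=\max\Big\{X_0+L_0+g(t),\ \sup_{s\le t}\big(X_s+g(t-s)\big)\Big\}-X_t\ \ge0.
\]
By the law of the iterated logarithm there is $a_0$ such that, with probability at least $1/2$, an $S$-walk started at $0$ satisfies $h(S_s)>-a_0-g(s)$ for all $s\geq 0$. Hence \eqref{eq:u} gives
\begin{equation}\label{eq:ahead}
u_t(x)\ge\rho/4\qquad\text{whenever }h(x)\ge X_t+\ell_t+a_0.
\end{equation}
Subadditivity of $g$, followed by \eqref{eq:ZA}, gives
\begin{align}
\ell_{t+s}&\le\max\Big\{\ell_t+g(s)+X_t-X_{t+s},\ \sup_{a\le s}\big(X_{t+a}-X_{t+s}+g(s-a)\big)\Big\}\label{eq:ell1}\\
&\le\ell_t+g(s)+2\sup_{a\le s}|Z_{t+a}-Z_t|.\label{eq:ell2}
\end{align}

\begin{lemma}\label{lem:return}
The following holds if $L_*$ is a large enough constant. Let $T$ be a finite stopping time and $T'=\inf\{t\ge T:\ell_t\le L_*\}$. Then, for all $k\ge1$,
\[
\E\big[(T'-T)^k\mid\F_T\big]\le C_k(1\vee\ell_T)^{3k}.
\]
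\end{lemma}

\begin{proof}
We work conditionally on $\F_T$. We define stopping times $s_0=T\le s_1\le\cdots$, write $\lambda_j=\ell_{s_j}$, and stop at the first index $N$ with $\lambda_N\le L_*$. If $L:=\lambda_j>L_*$, let
\[
s^*=\inf\{s\geq 0:X_{s_j+s}-X_{s_j}-\kappa s/L\ge3\kappa L\},\qquad s_{j+1}=s_j+\min(s^*,2L^2).
\]
Take $L_*\ge a_0$. By \eqref{eq:ahead} and Lemma~\ref{lem:step}, we have $s^*\le2L^2$ with conditional probability at least $1-e^{-c\sqrt{\log L}}$.

On this event, apply \eqref{eq:ell1} with $t=s_j$ and $s=s^*$. The first term of the maximum is at most $L+g(2L^2)-3\kappa L$, which is negative for large $L$. By the definition of $s^*$, for $a\le s^*$ we have $X_{s_j+a}-X_{s_j+s^*}\le-\kappa(s^*-a)/L$. The second term is therefore at most
\[
\sup_{a\ge0}\big(C(\log L)^{1/8}\sqrt a-\kappa a/L\big)\le CL(\log L)^{1/4-1/3}\le L/2 .
\]
So $\lambda_{j+1}\le L/2$ on this event.

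In all cases, \eqref{eq:ell2} bounds the conditional $L^{2k}$ norm of $\lambda_{j+1}$ by $C_kL(\log L)^{1/8}$. By the Cauchy--Schwarz inequality,
\[
\E[\lambda_{j+1}^k\mid\F_{s_j}]\le L^k\Big(2^{-k}+C_k(\log L)^{k/8}e^{-c\sqrt{\log L}}\Big).
\]
Choose $L_*$ so that for $k=1$ the right side is at most $3L/4$ for all $L\geq L_*$. Then $\P(N>j)\le\lambda_0(3/4)^j$. For general $k$ the right side is at most $3L^k/4+C_k$, so that $\E[\lambda_j^k;\,N>j]\le\lambda_0^k+4C_k$. Finally,
\[
\|T'-T\|_k\le2\sum_{j\ge0}\big\|\lambda_j^2\mathbf 1_{N>j}\big\|_{2k}\,\P(N>j)^{1/(2k)}\le C_k(1\vee\lambda_0)^3.\qedhere
\]
\end{proof}

\subsection{Consequences}

Fix a large $L_*$. Let $T_0$ be the first time at which $\ell_t\le L_*$, and let $T_{j+1}$ be the first such time in $[T_j+2L_*^2,\infty)$. We call $[T_j,T_j+2L_*^2]$ the $j$-th \emph{cycle}. A cycle is \emph{productive} if, during it, $A$ increases by at least $1$ and an infection occurs at a height within $\kappa(L_*)L_*$ of $X_{T_j}$.

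By Lemma~\ref{lem:step}, \eqref{eq:ZA} and \eqref{eq:max}, the $j$-th cycle is productive with probability at least $1/2$ given $\F_{T_j}$. By \eqref{eq:ell2} and Lemma~\ref{lem:return},
\begin{equation}\label{eq:gaps}
\E[T_0^k]\le C_kL_0^{3k},\qquad\E[(T_{j+1}-T_j)^k\mid\F_{T_j}]\le C_k.
\end{equation}

\begin{proposition}\label{prop:cycles}
There is $\alpha>0$ such that, for $t\ge L_0^4$ and $1\le s\le t$,
\[
\P\big([t-s,t]\text{ contains fewer than $4\alpha s$ productive cycles}\big)=O(s^{-\infty}).
\]
\end{proposition}

\begin{proof}
We first look for a time $T_j$ in $[t-s,t-s/2]$. If there is none, then either $T_0>t/2$, or for some integer $i\ge0$ there is a $T_j\in[t-s-i-1,t-s-i)$ with $T_{j+1}-T_j>i+s/2$. An interval of unit length contains at most one $T_j$. By \eqref{eq:gaps}, the probability of this event is therefore at most
\[
C_k(L_0^3/t)^k+\sum_{i\ge0}C_k(i+s/2)^{-k}\le C_kt^{-k/4}+C_ks^{1-k}
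\]
for every $k\geq2$.

Let $m_1$ bound the conditional means of the gaps $T_{j+1}-T_j$, and let $N=\lfloor s/(4m_1)\rfloor$. Start from the first $T_j\ge t-s$. By \eqref{eq:gaps} and Burkholder's inequality, the next $N$ gaps add up to more than $s/2$ with probability $O(s^{-\infty})$. By Azuma's inequality, fewer than $N/3$ of the corresponding cycles are productive with probability at most $e^{-cN}$. We can thus take $4\alpha=1/(13m_1)$.
\end{proof}

This value of $\alpha$ is fixed from now on.

\begin{corollary}\label{cor:ballistic}
Let $D_t=\sup_{s\le t}(X_{t-s}+2\alpha s)-X_t$.
\begin{enumerate}
\item[(i)] Uniformly in $t\ge L_0^4$, we have $\P(D_t>y)=O(y^{-\infty})$.
\item[(ii)] With constants depending on $L_0$, we have $\P(\exists s\ge t:X_s-X_0<3\alpha s)=O(t^{-\infty})$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $y$ is large. Apply Proposition~\ref{prop:cycles} to all integers $s\in[y/(6\alpha)-1,t]$. Outside an event of probability $O(y^{-\infty})$ we get $A_t-A_{t-s}\ge3\alpha s$ for all real $s\in[y/(6\alpha),t]$. By \eqref{eq:max}, outside an event of probability $Ce^{-cy}$ we have $Z_{t-s}-Z_t\le y/2+\alpha s$ for all $s\le t$. With \eqref{eq:ZA}, these two facts give $D_t\le y$. For (ii), apply the proposition to the intervals $[0,i]$ with integer $i\ge\lfloor t\rfloor$, and use \eqref{eq:ZA} and \eqref{eq:max} again.
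\end{proof}

\section{Relaxation far from the front}\label{sec:far}

\subsection{Exponential weights and finite speed of propagation}

Whatever its infection time, the height of particle $i$ at time $t$ is at most its \emph{envelope}
\[
e_i(t)=\max_{s\le t}h(S^i_s)+2\max_{s\le t}|h(Y^i_s)|.
\]
By \eqref{eq:max}, the variable $\zeta_i=\sup_{t\geq 0}(e_i(t)-\alpha t/2)-h(S^i_0)$ has an exponential tail. Let $\psi(\gamma)$ be the larger of the two sums $\sum_zp(z)(e^{\gamma h(z)}-1)$, with $p\in\{p_S,p_I\}$. By symmetry, $\psi(\gamma)=\psi(-\gamma)=O(\gamma^2)$. We fix $\gamma>0$ so small that
\begin{equation}\label{eq:gamma}
\psi(\gamma)\le\gamma\alpha/2\qquad\text{and}\qquad\E[e^{\gamma\zeta_i}]\le2.
\end{equation}

\begin{definition}
The \emph{weight} of a particle at $x$ is $e^{\gamma h(x)}$, and $W(\sigma)$ is the total weight of the visible particles. Let $m(\sigma)\in(-\infty,\infty]$ be the least $m$ such that
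\[
W(\sigma)\le e^{\gamma m}\qquad\text{and}\qquad\rho-u(x)\le\rho e^{-\gamma(h(x)-m)}\quad\text{for all }x.
\]
We set $B(\sigma)=m(\sigma)-\max_{x\in I}h(x)\geq0$.
\end{definition}

Thus $B(\sigma)$ is small when few particles are close to the front and the cloud approaches equilibrium quickly ahead of it. Standard initial conditions have $B(\sigma)<\infty$. Condition \eqref{eq:init} holds with $L_0=1+B(\sigma)+\gamma^{-1}\log2$.

\begin{lemma}\label{lem:crude}
\begin{enumerate}
\item[(i)] For some $C$, the process $e^{-Ct}W(\sigma_t)$ is a supermartingale. Moreover,
\[
\P_\sigma\Big(\sup_{s\le t}|X_s-X_0|>B(\sigma)+Ct+y\Big)\le2e^{-\gamma y}\qquad(y\geq 0).
\]
\item[(ii)] Let $M\ge m(\sigma)+\alpha t$. The $S$-trajectories of the cloud whose height exceeds $M-\alpha(t-s)$ at every time $s\le t$ have, at time $t$, an intensity at least $\rho(1-2e^{-\gamma(h(x)-M)})$.
\end{enumerate}
\end{lemma}

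\begin{proof}
Since $u_t\le\rho$, Lemma~\ref{lem:poisson} shows that the drift of $W$ is at most $CW$. For the upper deviations of $X$, use $e^{\gamma X_s}\le W(\sigma_s)$ and the maximal inequality. For the lower deviations, use \eqref{eq:ZA} and the supermartingale $e^{-\gamma(Z_s+\alpha s)}$.

For (ii), reverse time as in \eqref{eq:u}. The difference between $\rho$ and the intensity is at most
\[
\mathrm E_x[\rho-u(S_t)]+\rho\,\mathrm P_x\big(\exists s:h(S_s)\le M-\alpha s\big).
\]
Each term is at most $\rho e^{-\gamma(h(x)-M)}$, because $e^{-\gamma(h(S_s)+\alpha s)}$ is a supermartingale.
\end{proof}

\subsection{Ahead of the front}

\begin{proposition}\label{prop:tight}
There is $C_0$ such that, if $b\ge1\vee B(\sigma)$ and $t\ge C_0b^4$, then $\E_\sigma[B(\sigma_t)^k]\le C_k$ for all $k$. Moreover, if $B(\sigma)<\infty$, then for all $k$
\begin{equation}\label{eq:moments}
\sup_{t\ge0}\E_\sigma[B(\sigma_t)^k]<\infty\qquad\text{and}\qquad
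\sup_{t\ge0}\E_\sigma\Big[\sup_{s\le1}|X_{t+s}-X_t|^k\Big]<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Let
\[
M_t=\max\Big\{m(\sigma)+\alpha t,\ \sup_{s\le t}\big(X_s+\alpha(t-s)\big)\Big\}.
\]
This process grows at speed $\alpha$, and it jumps only when an infected particle lands above it. Let $V_t=V'_t+V''_t$, where
\[
V'_t=e^{-\gamma M_t}W(\sigma_t),\qquad V''_t=\sum_xu_t(x)e^{-\gamma|h(x)-M_t|}.
\]
Since $u_t\leq\rho$, we have $V''_t\le K$ for a constant $K$. We bound the drift of $V$ term by term.
\begin{itemize}
\item The evolution of $u_t$ and the appearances in item 2 of Lemma~\ref{lem:poisson} contribute at most $K\sum_zp_S(z)$. Here we use that infected sites have height at most $M_t$.
\item The linear growth of $M$ contributes at most $-\gamma\alpha V'+\gamma\alpha K$.
\item We split the jump of a visible particle into three stages. First the particle moves while $M$ stays fixed, which contributes at most $\psi(\gamma)V'$.

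Next, if it is infected and has landed above $M$, then $M$ is raised by some $\delta\le R$. This changes $V$ by at most
\[
-(1-e^{-\gamma\delta})V'+(e^{\gamma\delta}-1)K\le(1-e^{-\gamma\delta})(Ke^{\gamma R}-V').
\]
The right side can be positive only if $V'<Ke^{\gamma R}$. In that case a bounded number of visible particles are within distance $R$ of height $M$, so these jumps have bounded rate and contribute at most $C$.

Last, an infected particle that has landed on $x$ replaces the intensity $u(x)$ by a Poisson number of particles with that mean. As now $h(x)\le M$, this leaves the mean of $V$ unchanged.
\end{itemize}
By \eqref{eq:gamma}, the drift of $V$ is at most $C-\gamma\alpha V/2$. Since $V\ge0$ and $V_0\le1+K$, localization and Fatou's lemma give $\sup_t\E_\sigma[V_t]\le C$.

Lemma~\ref{lem:crude}(ii) and \eqref{eq:u} give $\rho-u_t(x)\le2\rho e^{-\gamma(h(x)-M_t)}$. Hence
\[
B(\sigma_t)\le M_t-X_t+\gamma^{-1}\log(2+V_t).
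\]
If $\alpha t\ge B(\sigma)$, then $M_t-X_t\le D_t$. The first claim now follows from Corollary~\ref{cor:ballistic}(i). For $t\le C_0b^4$, the moments of $M_t-X_t$ are bounded in terms of $b$ by Lemma~\ref{lem:crude}(i). This proves the first part of \eqref{eq:moments}. The second part follows by applying Lemma~\ref{lem:crude}(i) to $\sigma_t$.
\end{proof}

\subsection{Behind the front}

A susceptible particle may slip behind the front, unless the walks are nearest-neighbour on $\Z$. We show that it does not survive long there.

\begin{proposition}\label{prop:behind}
Fix a state $\sigma$ with $J=\emptyset$ and $B(\sigma)<\infty$, and fix $\epsilon\in(0,1)$. Let
\[
\Lambda_t=\{x:X_0-t^{0.1}\le h(x)\le X_{(1-\epsilon)t}\}.
\]
Outside an event of probability $O(t^{-\infty})$, every site of $\Lambda_t$ has been visited by an infected particle by time $t$, and $\Lambda_t$ contains no susceptible particle during $[t,t+1]$. The constants depend on $\sigma$ and $\epsilon$.
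\end{proposition}

\begin{proof}
Let $\Omega_t$ be the event that $X_{(1-\epsilon)t}-X_0\le t^2$ and that, for each $a\in h(\Lambda_t)$, at least $t^{0.2}$ infections occur before time $(1-\epsilon/2)t$ at heights within $\sqrt t$ of $a$. We claim that $\P(\Omega_t^c)=O(t^{-\infty})$.

By \eqref{eq:moments} and Proposition~\ref{prop:cycles}, we may assume the following for every integer $i\le t$. The front oscillates by at most $t^{0.1}$ on $[i,i+1]$, and $[i,i+t^{0.3}]$ contains at least $t^{0.2}$ productive cycles. Given $a\in h(\Lambda_t)$, there is then an integer $i\le(1-\epsilon)t$ with $|X_i-a|\le t^{0.1}$. The productive cycles in $[i,i+t^{0.3}]$ provide infections at heights $a+O(t^{0.4})$. This proves the claim.

Now fix $a\in\Z$ and a deterministic path $w$ with $|h(w)-a|\le\sqrt t$ on $[t-t^{0.9},t]$. Consider an $I$-walk started before time $(1-\epsilon/2)t$ at a height within $\sqrt t$ of $a$. By Lemma~\ref{lem:meet}, it meets $w$ during $[t-t^{0.9},t]$ with probability at least $ct^{-0.05}$. Lemma~\ref{lem:fresh} gives
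\begin{equation}\label{eq:avoid}
\P\big(\Omega_t,\ a\in h(\Lambda_t),\ w\text{ meets no infected particle up to time }t\big)\le e^{-ct^{0.15}}.
\end{equation}
On $\Omega_t$ there are $O(t^2)$ possible values of $a$. Taking constant paths $w$ proves the first assertion.

For the second, consider the $S$-trajectories of the cloud that visit height $a$ during $[t,t+1]$. Their total intensity is at most $C$. By \eqref{eq:max}, those that violate the condition imposed on $w$ have intensity at most $Ce^{-ct^{0.1}}$. A particle with trajectory $w$ is still susceptible at time $t$ if and only if $w$ has avoided the infected particles of the system without it. In that case, adding it changes neither $\Omega_t$ nor $\Lambda_t$. By the Mecke formula \cite[Theorem 4.1]{LP} and \eqref{eq:avoid}, the expected number of offending particles on $\Omega_t$ is at most $Ct^2e^{-ct^{0.1}}$.
\end{proof}

\section{Coupling seen from the front: proof of Theorem~\ref{thm:ergodic}}\label{sec:coupling}

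The plan is to let one infected particle run ahead of all the others and start a new infection in a cloud of prescribed intensity. With positive probability the rest of the system never interferes with this new infection, which can then be shared by two copies.

\subsection{The reference process}

Choose a constant $a_1\geq\alpha$ with the following property. For each $j\ge0$, every site of height $0$ is joined to $(j,0)$ by a path with steps in the support of $p_I$ and with heights at most $j+a_1-\alpha$. Such a constant exists: repeat one upward step until the height is at least $j$, and then correct one of finitely many possible offsets. The \emph{reference process} is the process started from the state
\[
\sigma^*=(\{0\},\emptyset,u^*),\qquad u^*(x)=\rho\big(1-2e^{-\gamma(h(x)-a_1)}\big)_+ .
\]
Let $X^*$ be its front. For an integer $n$, let $\varphi^*$ be the first time $t$ at which it has a susceptible particle at height at most $\alpha t-n$.

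\begin{lemma}\label{lem:ref}
There is $n>R$ such that $\P(\varphi^*=\infty)\ge1/2$ and $\P(t\le\varphi^*<\infty)=O(t^{-\infty})$.
\end{lemma}

\begin{proof}
Fix $n\ge0$. By Corollary~\ref{cor:ballistic}(ii) and Proposition~\ref{prop:behind} with $\epsilon=1/2$, the probability that a susceptible particle is within distance $R$ of the line $s\mapsto\alpha s-n$ at some time $s\in[t,t+1]$ is $O(t^{-\infty})$. Summing over $t$ gives the tail bound for every $n$.

Now take $n=0$. By the Borel--Cantelli lemma, no susceptible particle crosses the line after some finite time. Only finitely many have crossed it before, because $u^*$ vanishes at negative heights. Each of them is eventually infected. Indeed, the difference between its $S$-trajectory and the trajectory of the initial infected particle is an irreducible recurrent walk on $G$. Therefore $h(x)-\alpha t$ is almost surely bounded below over all times $t$ and all positions $x$ of susceptible particles at time $t$. So $\P(\varphi^*=\infty)\to1$ as $n\to\infty$.
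\end{proof}

We fix this $n$. By Proposition~\ref{prop:tight} we can also fix $b_0$ such that
\begin{equation}\label{eq:b0}
\P_\sigma(B(\sigma_t)\le b_0)\ge1/2\qquad\text{whenever }t\ge C_0(1\vee B(\sigma))^4.
\end{equation}

\subsection{A trial}

\begin{definition}
A state is \emph{isolated at $x$} if it has an infected particle at $x$, its other visible particles have total weight at most $\frac14e^{\gamma(h(x)-2n)}$, and $u\ge u^*(\,\cdot-x)$.
\end{definition}

\begin{lemma}\label{lem:isolate}
There is $j_0$ such that, for every integer $j\ge j_0$,
\[
\inf_{\sigma:\,B(\sigma)\le b_0}\P_\sigma\big(\sigma_1\text{ is isolated at }(X_0+j,0)\big)>0.
\]
\end{lemma}

\begin{proof}
Assume $X_0=0$, and tag an infected particle at height $0$. With a probability bounded below in terms of $j$, its jumps during $[0,1]$ are exactly those of a fixed path to $(j,0)$ as above. Condition on such a trajectory.

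Consider the modified process in which all appearances of particles at the site of the tagged one are suppressed. In the true process these appearances have bounded rate between the jumps of the tagged particle, and at each of its jumps there is none with probability at least $e^{-\rho}$. On the event that there are none, the true law on $[0,1]$ therefore has a density at least $c(j)>0$ with respect to the modified law.

Let $W'_t$ be the total weight of the untagged visible particles. In the modified process $e^{-Ct}W'_t$ is a supermartingale, as in Lemma~\ref{lem:crude}, with $C$ independent of $j$. So, with probability at least $1/2$, we have $W'\le2e^{C+\gamma b_0}$ on $[0,1]$. For large $j$ this bound is at most $\frac14e^{\gamma(j-2n)}$. All infected particles then stay at heights at most $j+a_1-\alpha$ during $[0,1]$. Lemma~\ref{lem:crude}(ii) with $M=j+a_1$ gives $u_1\ge u^*(\,\cdot-(j,0))$.
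\end{proof}

We now define a \emph{trial} from an isolated state. After a translation, the state is isolated at $0$. Split the cloud into independent clouds with intensities $u^*$ and $u-u^*$. The particles of the first cloud and the infected particle at $0$ are called \emph{new}, and all the others \emph{old}. On their own, the new particles define a reference process. Let
\[
\varphi^\circ=\inf\{t\ge0:e_i(t)\ge\alpha t-2n\text{ for some old particle }i\},\qquad\varphi=\varphi^\circ\wedge\varphi^*.
\]
The trial \emph{fails} at time $\varphi$, and at that time we uncover the particles responsible for the failure. Since envelopes do not depend on infection times, $\varphi^\circ$ is independent of the reference process.

Before $\varphi$, a strip of width $n>R$ separates the old particles from the susceptible new ones. Hence no old particle infects a new one up to and including time $\varphi$, and until then the new particles evolve exactly as the reference process. In particular,
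\begin{equation}\label{eq:agree}
\text{on $\{\varphi=\infty\}$, $\eta_t$ equals the reference configuration on $\{h\ge\alpha t-2n\}$ for all $t$.}
\end{equation}

Let $T\le\varphi$ be a stopping time for the uncovered information, possibly enlarged by independent randomness. By the remark after Lemma~\ref{lem:poisson}, on $\{T<\infty\}$ the conditional law of the configuration at time $T$ is described by a state $\hat\sigma_T$. The uncovered particles that are still susceptible are placed in its component $J$.

\begin{lemma}\label{lem:trial}
Uniformly over isolated states, stopping times $T\le\varphi$ and $t\ge1$,
\[
\P(\varphi^\circ=\infty)\ge c,\qquad\P(t\le\varphi<\infty)=O(t^{-\infty}),\qquad\P\big(T\le t,\ B(\hat\sigma_T)>Ct\big)\le Ce^{-ct}.
\]
\end{lemma}

\begin{proof}
Let $\Xi$ be the supremum of $h(S^i_0)+\zeta_i$ over the old particles. All their envelopes are at most $\Xi+\alpha t/2$ at time $t$.

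Let $y\ge-2n$. By \eqref{eq:gamma}, the probability that some initially visible old particle has $h(S_0^i)+\zeta_i\ge y$ is at most $\frac12e^{-\gamma(y+2n)}$. The number of old particles of the cloud with this property is an independent Poisson variable. Its mean is at most
\[
\sum_x\rho\,\min\big(1,2e^{-\gamma(h(x)-a_1)}\big)\min\big(1,2e^{-\gamma(y-h(x))}\big)\le Ce^{-\gamma y/2}.
\]
Thus $\P(\Xi<-2n)\ge c$ and $\Xi$ has an exponential tail. If $\varphi^\circ<\infty$, then $\Xi\ge\alpha\varphi^\circ/2-2n$. With Lemma~\ref{lem:ref}, this gives the first two bounds.

For the third, note that $B$ is bounded on isolated states. By Lemma~\ref{lem:crude}(i) and the estimates above, the following hold outside an event of probability $Ce^{-ct}$.
\begin{itemize}
\item For all $s\le t$ we have $W(\sigma_s)\le e^{Ct}$ and $|X_s|\le Ct$.
\item We have $\Xi\le t$, and at most $Ct$ old particles of the cloud satisfy $h(S^i_0)+\zeta_i\ge-2n$.
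\item At most $Ct$ new $S$-trajectories visit $\{h\le\alpha t\}$ by time $t$. Indeed, their number is Poisson with mean $O(t)$.
\end{itemize}
Suppose also that $T\le t$. A failure then uncovers at most $Ct$ particles, all at heights at most $Ct$, so $W(\hat\sigma_T)\le e^{Ct}$. A new particle whose $S$-trajectory has stayed above height $Ct$ is still hidden. Lemma~\ref{lem:crude}(ii), applied to $\sigma^*$, now gives $m(\hat\sigma_T)\le Ct$. Hence $B(\hat\sigma_T)\le Ct$.
\end{proof}

\subsection{Repeating the trials}

\begin{proposition}\label{prop:coupling}
Let $\sigma,\sigma'$ be states with $b:=1\vee B(\sigma)\vee B(\sigma')<\infty$. The processes started from $\sigma$ and $\sigma'$ can be coupled so that the following holds for a random time $\tau_c$ with $\E[\tau_c^k]\le C_kb^{4k}$ for all $k$. For $t\ge\tau_c$, the difference $X_t-X'_t$ is constant, and the configurations seen from the fronts agree on $\{h\ge-\alpha t\}$.
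\end{proposition}

In this coupling the hidden particles are resampled from their conditional law at certain stopping times. This changes neither the law of the evolution of the infected particles nor the law of the configuration at any fixed time. We use no other property of the marginals.

\begin{proof}
We proceed in \emph{rounds}. Let $\bar b$ be the maximum of $1$ and of the values of $B$ in the two copies at the start of a round.
\begin{description}
\item[Step 0.] Run the two copies independently for a time $C_0\bar b^4$. End the round unless $B\le b_0$ in both.
\item[Step 1.] Run them independently for one more unit of time. End the round unless each is isolated at $(X+j_0,0)$, where $X$ is its front at the start of this step.
\item[Step 2.] Run a trial in each copy, with the same new particles up to translation and with independent old particles. End the round when one of the two trials fails.
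\end{description}
In Step 2 the new particles are infected at the same times in both copies, and the two old clouds are independent. So observing one copy gives no further information on the hidden particles of the other. At the end of a round each copy is therefore described by a state, and the next round starts from these states.

By \eqref{eq:b0} and Lemmas~\ref{lem:ref}, \ref{lem:isolate} and~\ref{lem:trial}, each round lasts for ever with conditional probability at least some $\delta>0$. On the event that a round ends, the duration of its Step 2 and the next value of $\bar b$ have conditional moments of all orders, with bounds that do not depend on the past. This follows from Proposition~\ref{prop:tight} if the round ends at Step 0 or Step 1, and from Lemma~\ref{lem:trial} if it ends at Step 2. Let $\tau$ be the time at which Step 2 of the final round begins. Minkowski's inequality gives
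\[
\|\tau\|_k\le C_0b^4+C_k\sum_{i\ge0}(1-\delta)^{i/k}\le C_kb^4.
\]

The reference process of the final round has the law $\P_{\sigma^*}(\,\cdot\mid\varphi^*=\infty)$. By Corollary~\ref{cor:ballistic}(ii), there is a time $\tau^*$ with finite moments of all orders such that $X^*_s\ge3\alpha s$ for $s\ge\tau^*$. Set $\tau_c=2\tau+\tau^*$, and let $t\ge\tau_c$. By \eqref{eq:agree}, both fronts are fixed translates of $X^*_{t-\tau}$. Moreover, the two configurations seen from the fronts agree down to depth $2\alpha(t-\tau)\ge\alpha t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
Let $\sigma$ be a standard initial condition. Apply Proposition~\ref{prop:coupling} to $\sigma$ and $\sigma_s$, and average over $\sigma_s$ using \eqref{eq:moments}. This gives
\[
\sup_{s\ge0}\|\tilde\mu_{t+s}-\tilde\mu_t\|_{\{h\ge-\alpha t\}}=O(t^{-\infty}).
\]
The restrictions of $\tilde\mu_t$ to each set $\{h\geq -a\}$ therefore converge in total variation. The limits are consistent and define $\nu$. Letting $s\to\infty$ gives the stated rate. Proposition~\ref{prop:coupling}, applied to two initial conditions, shows that $\nu$ does not depend on $\sigma$.
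\end{proof}

\section{Limit theorems}\label{sec:limit}

\subsection{Mixing and spreading of the increments}

Fix a standard initial condition $\sigma$. Let $\xi_i=X_{i+1}-X_i$, and let $\mathbf P_m$ be the law of $(\xi_{m+i})_{i\ge0}$. For a sequence of random variables, the strong mixing coefficient $a(m)$ is the supremum of $|P(E\cap E')-P(E)P(E')|$ over all $i$, all events $E$ depending on the terms of index less than $i$, and all events $E'$ depending on the terms of index at least $i+m$.

\begin{lemma}\label{lem:mixing}
The laws $\mathbf P_m$ converge in total variation to a stationary law $\mathbf P$ that does not depend on $\sigma$. Under $\mathbf P$, the variable $\xi_0$ has finite moments of all orders and $a(m)=O(m^{-\infty})$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:coupling} to $\sigma_i$ and $\sigma$. Together with \eqref{eq:moments}, it gives
\[
\epsilon_m:=\sup_{i\geq 0}\E\,\big\|\P\big((\xi_{i+m+j})_{j\ge0}\in\cdot\mid\F_i\big)-\mathbf P_m\big\|_{\mathrm{TV}}=O(m^{-\infty}).
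\]
In particular $\|\mathbf P_{i+m}-\mathbf P_m\|_{\mathrm{TV}}\le\epsilon_m$, so the limit exists and is stationary. It is independent of $\sigma$ by Proposition~\ref{prop:coupling}. Under every $\mathbf P_i$ we have $a(m)\le2\epsilon_m$, and the moments of $\xi_0$ are bounded by \eqref{eq:moments}. Both bounds pass to the limit.
\end{proof}

The next lemma will show that the limiting variance is positive.

\begin{lemma}\label{lem:spread}
We have $\max_{a\in\Z}\P(X_t=a)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Fix $N\ge1$. Let $\sigma'$ be a state with $B(\sigma')\le b_0$, and let $j\in\{j_0+1,\dots,j_0+N\}$. Let $\pi(\sigma',j)$ be the probability, starting from $\sigma'$, that the state at time $1$ is isolated at $(X_0+j,0)$ and that the ensuing trial never fails. Lemmas~\ref{lem:ref}, \ref{lem:isolate} and~\ref{lem:trial} give $\pi(\sigma',j)\ge\delta_N>0$.

Run the rounds of Proposition~\ref{prop:coupling} for a single copy, with one change. If Step 0 ends in a state $\sigma'$ with $B(\sigma')\le b_0$, choose $j$ uniformly in $\{j_0+1,\dots,j_0+N\}$. With probability $\delta_N/\pi(\sigma',j)$, continue the round with $j$ in place of $j_0$; otherwise end it. Almost surely some round lasts for ever.

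Condition on the past up to the end of such a Step 0, and let $\mathcal A$ be a set of paths. Recall that $\varphi^\circ$ is independent of the reference process. The probability that a given $j$ is chosen, that the round lasts for ever and that $X^*\in\mathcal A$ is therefore
\[
N^{-1}\delta_N\,\P_{\sigma^*}(X^*\in\mathcal A\mid\varphi^*=\infty).
\]
Let $T$ be the end of Step 0 of the final round. It follows that the final value of $j$ is uniform and independent of $(T,X_T,X^*)$. Almost surely, $X_t=X_T+j+X^*_{t-T-1}$ for all large $t$. Hence $\limsup_t\max_a\P(X_t=a)\le1/N$.
\end{proof}

\subsection{Law of large numbers, invariance principle and shape theorem}

We use the following classical facts \cite{Dav,OY}. Let $(\xi_i)$ be a stationary sequence with $E[\xi_0^4]<\infty$ and $\sum_ma(m)^{1/2}<\infty$. Then $|\mathrm{Cov}(\xi_0,\xi_m)|\le Ca(m-1)^{1/2}\|\xi_0\|_4^2$, so the series
\[
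\varsigma^2=\mathrm{Var}(\xi_0)+2\sum_{m\ge1}\mathrm{Cov}(\xi_0,\xi_m)
\]
converges. If $\varsigma>0$, the process $(\varsigma\sqrt N)^{-1}\sum_{i<Nt}(\xi_i-E\xi_0)$, $t\in[0,1]$, converges in law to standard Brownian motion.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $v$ be the mean of $\xi_0$ under $\mathbf P$, and define $\varsigma^2$ under $\mathbf P$ as above. Since $\mathbf P$ is mixing, Birkhoff's theorem shows that the event $\{N^{-1}\sum_{i<N}\xi_i\to v\}$ has $\mathbf P$-probability one. This event is shift-invariant, so it has the same probability under every $\mathbf P_m$. By Lemma~\ref{lem:mixing}, that probability is one. By \eqref{eq:moments} and the Borel--Cantelli lemma,
\begin{equation}\label{eq:osc}
\sup_{s\le1}|X_{i+s}-X_i|=o(\sqrt i)\qquad\text{almost surely}.
\end{equation}
Thus $X_t/t\to v$ almost surely, and $v\ge3\alpha$ by Corollary~\ref{cor:ballistic}(ii).

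Suppose that $\varsigma=0$. Under $\mathbf P$,
\[
\mathrm{Var}\Big(\sum_{i<N}\xi_i\Big)=N\varsigma^2-2\sum_{m\ge1}\min(m,N)\,\mathrm{Cov}(\xi_0,\xi_m),
\]
and this is bounded in $N$ because the covariances are $O(m^{-\infty})$. Since $\mathbf P_m\to\mathbf P$ in total variation, the sequence $(X_N-vN)_N$ is then tight. As $X_N$ is an integer, this contradicts Lemma~\ref{lem:spread}. So $\varsigma>0$, and the invariance principle holds under $\mathbf P$.

For fixed $m$, dropping the first $m$ increments does not affect the scaling limit, and the law of the remaining ones is within $\epsilon_m$ of $\mathbf P$. Letting $m\to\infty$ and using \eqref{eq:osc} gives the invariance principle for $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shape}]
The map $x\mapsto-x$ preserves the dynamics and the class of standard initial conditions. Hence the lowest height of an infected particle is asymptotic to $-vt$ almost surely. With Theorem~\ref{thm:limit}, this gives the second inclusion. For the other assertions, apply Proposition~\ref{prop:behind} to the process and to its reflection at all integer times, with $\epsilon$ replaced by some $\epsilon'<\min(1,\epsilon/v)$. The Borel--Cantelli lemma and the laws of large numbers for the two fronts complete the proof.
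\end{proof}

\appendix

\section{Random walk estimates}\label{app}

Let $U$ be an $S$-walk or an $I$-walk started at $0$, and let $\theta^2>0$ be the variance of $h(U_1)$. The exponential martingales of $h(U)$ give
\begin{equation}\label{eq:max}
\P\Big(\sup_{s\le t}|h(U_s)|\ge y\Big)\le2\exp\big(-c\min(y,y^2/t)\big).
\end{equation}
We also use the local limit theorem: uniformly in $x\in G$ and $t\ge1$,
\begin{equation}\label{eq:lclt}
\P(U_t=x)=\frac{e^{-h(x)^2/(2\theta^2t)}}{|H|\sqrt{2\pi\theta^2t}}+O(1/t).
\end{equation}
For $H=\{0\}$, see \cite[Chapter 2]{LL}. The general case follows by Fourier inversion. Since the jumps generate $G$, the characters that are non-trivial on $H$ contribute $O(e^{-ct})$.

\begin{lemma}\label{lem:meet}
Let $t$ be large, $1\le s\le t/2$ and $1\le K\le(\log t)^{1/3}$. Let $w:[t-s,t]\to G$ be a deterministic measurable path with $|h(w)|\le K\sqrt t$. Then
\[
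\P\big(U_a=w_a\text{ for some }a\in[t-s,t]\big)\ge e^{-CK^2}\sqrt{s/t}.
\]
\end{lemma}

\begin{proof}
Let $\Theta=\int_{t-s}^t\mathbf 1_{U_a=w_a}\,da$. By \eqref{eq:lclt}, $\E[\Theta]\ge cst^{-1/2}e^{-CK^2}$. We also have $\sup_x\P(U_a=x)\le Ca^{-1/2}$ for all $a>0$, so the Markov property gives $\E[\Theta^2]\le C\sqrt s\,\E[\Theta]$. The claim follows from $\P(\Theta>0)\ge\E[\Theta]^2/\E[\Theta^2]$.
\end{proof}

\end{document}
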